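\documentclass[10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem*{Prob}{Problem}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Ex}{Example}
\newtheorem{Rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title{Lie's problem for higher symmetries: the local classification of two-dimensional superintegrable metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the local form, near a general point and over the complex numbers, of all analytic $2$-dimensional metrics, with or without a magnetic field, whose unit speed trajectories admit two independent integrals polynomial or rational in the momenta. The degrees of the integrals are arbitrary. Every such system is obtained by an explicit procedure from a pair of rational functions of one variable, and this pair can be chosen freely. The main step is to show that the field of all integrals is generated by two elements with Poisson bracket $1$. In the absence of a magnetic field, time reversal has one of six normal forms, which correspond to the simple singularities of plane curves. We also prove that every finite jet of a metric is the jet of a metric with two independent polynomial integrals.
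\end{abstract}

\section{Introduction}

\subsection{Definitions and conventions}\label{sec.def}

All objects are holomorphic. A real-analytic Riemannian or Lorentzian metric is replaced by its complexification. A property holds at a \emph{general} point if it holds outside a proper analytic subset.

A \emph{system} is a pair $(g,\beta)$ formed by a metric and a $2$-form, the magnetic field, on a connected surface $M$. We identify metrics with systems having $\beta=0$. Since we work locally, we may write $g=4\theta_1\theta_2$ and $\beta=d\theta_0$ with $1$-forms $\theta_i$. The energy level $\{\alpha\in T^*M: |\alpha-\theta_0|_g^2=1\}$ consists of the covectors
\begin{equation}\label{eq.alpha}
\alpha=\theta_0+w\,\theta_1+w^{-1}\theta_2,\qquad w\in\C^*.
\end{equation}
We regard $\alpha$ as a meromorphic $1$-form on $M\times\PP^1$ and put $\Omega=d\alpha$. The form $\Omega$ determines $(g,\beta)$. It has no zeros and has double poles along $w=0$ and $w=\infty$. The integral curves of its kernel are the unit speed trajectories, which for $\beta=0$ are the geodesics. By the Maupertuis principle, an energy level of a Hamiltonian with a potential is also a system in this sense.

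An \emph{integral} is a rational function $F$ of $w$, with coefficients meromorphic on $M$, such that $dF\wedge\Omega=0$. It is \emph{polynomial} if it is a Laurent polynomial in $w$. The integrals form a field $\K$. The \emph{bracket} of two integrals is defined by
$$
dF\wedge dG=\{F,G\}\,\Omega ,
$$
and it is again an integral because $\Omega$ is closed. The system is \emph{superintegrable} if $\{F,G\}\not\equiv0$ for some $F,G\in\K$, and \emph{polynomially superintegrable} if $F$ and $G$ can be chosen polynomial.

If $\beta=0$, the \emph{time reversal} $w\mapsto-w$ changes the sign of $\Omega$ and acts on $\K$. The even and the odd polynomial integrals are the restrictions of the integrals that are homogeneous polynomials in the momenta, i.e., of Killing tensors. For metrics, polynomial superintegrability is therefore the usual notion.

\subsection{The problem and the main results}

Lie \cite{Lie} asked for the surfaces whose geodesics admit several infinitesimal point transformations. Transformations depending also on the velocity are supplied by integrals: if $F\in\K$, the flow of a vector field $V$ with $i_V\Omega=dF$ permutes the trajectories. For these higher symmetries his question becomes the following one, which goes back to Darboux and Koenigs.

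\begin{Prob}
Find the local form of all $2$-dimensional superintegrable metrics.
\end{Prob}

See \cite[\S3.2]{BMMT} and \cite{MPW} for its history and for the related literature on potentials.

\subsubsection{Starting point: projective symmetries and integrals of low degree}

The problem for point transformations was solved near almost every point by Bryant, Manno and Matveev \cite{BMM}, and near the remaining points by Manno, Matveev and Salis \cite{MMS}. The metrics of their lists that have a $3$-dimensional projective algebra are superintegrable, with one linear and one quadratic integral.

Koenigs \cite{Koenigs} classified the metrics with two independent quadratic integrals. Matveev and Shevchishin \cite{MS} classified those with a linear and a cubic integral; see \cite{DMPS} for recent work on this case. Valent \cite{Valent} studied metrics with a linear integral and an integral of arbitrary degree. In all these results one of the integrals has degree at most two, which provides adapted coordinates. Without this assumption, Matveev \cite{Mat} proved that the bracket of two polynomial integrals depends algebraically on them and on the Hamiltonian. We know of no earlier classification in that generality, even for two cubic integrals.

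\subsubsection{The new results: normal forms for integrals of arbitrary degree}

\begin{Def}\label{def.seed}
A \emph{seed} is a pair $(t,s)$ of rational functions of $w$ such that
\begin{enumerate}
\item $t$ has a pole at $0$, and a pole with leading coefficient $1$ at $\infty$;
\item every pole of $s$ is a pole of $t$;
\item $dt$ and $ds$ have no common zero away from the poles of $t$.
\end{enumerate}
\end{Def}

Let $w_1=\infty$, $w_2=0$, $w_3,\dots,w_r$ be the poles of $t$, and let $k_1,\dots,k_r$ be their orders. Near $w_a$ choose a root $\zeta_a=t^{1/k_a}$, with $\zeta_1\sim w$. Define $u$ and $\lambda\neq0$ by
\begin{equation}\label{eq.ulambda}
\zeta_1=w+u+O(w^{-1}),\qquad \zeta_2=\lambda w^{-1}+O(1).
\end{equation}
The \emph{times} $T_{aj}$ of the seed are the coefficients of the polar parts of $s\,dt$:
\begin{equation}\label{eq.times}
s\,dt=T_{a0}\frac{d\zeta_a}{\zeta_a}+\sum_{j\geq1}T_{aj}\,d(\zeta_a^{\,j})+\text{(a form holomorphic at $w_a$)}.
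\end{equation}
We will see that, for fixed $k_a$, the times are local coordinates on the space of seeds, subject only to $\sum_aT_{a0}=0$. Let
$$
x=T_{11},\qquad y=T_{21}
$$
vary, and keep all the other times constant. This gives a two-parameter family of seeds. Their coefficients, and in particular $u$ and $\lambda$, are algebraic functions of $(x,y)$.

\begin{Def}
The \emph{standard model} of the seed is the system
\begin{equation}\label{eq.model}
g=4\lambda(x,y)\,dx\,dy,\qquad \beta=du\wedge dx .
\end{equation}
\end{Def}

Our main result is the following theorem.

\begin{Th}\label{th.main}
\begin{enumerate}
\item[(a)] Every standard model is superintegrable: $t$ and $s$ are integrals, and $\{t,s\}=1$.
\item[(b)] Every superintegrable system, in particular every superintegrable metric, is isomorphic to a standard model near a general point.
\end{enumerate}
\end{Th}

The families of curves just described are known in another context. They are the genus zero algebraic orbits of Krichever's Whitham hierarchy \cite{Kri}, see also \cite{TT}, and part (a) is a geometric reading of the string equation of that theory. Related hodograph constructions of metrics with one polynomial integral appear in \cite{PT,MP,Agapov}. The main content of Theorem \ref{th.main} is part (b), which rests on the next result.

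\begin{Th}\label{th.canonical}
Every superintegrable system has two integrals $t,s$ such that $\K=\C(t,s)$ and $\{t,s\}=1$.
\end{Th}

\begin{Cor}\label{cor.HJ}
Near a general point, in suitable coordinates and in a suitable gauge, the Hamilton--Jacobi equation of a superintegrable system has an elementary complete integral. It is the sum of an algebraic function and of a constant linear combination of logarithms of algebraic functions.
\end{Cor}

\begin{Ex}\label{ex.1}
If one of the functions $t,s$ is odd and the other is even, then $u\equiv0$ and the standard model is a metric (Remark \ref{rem.sym}). For instance, the family
$$
t=w+\frac{\lambda}{w},\qquad s=-\frac{w^2}{4}+\frac{x+y}{2}+\frac{\lambda^2}{4w^2},\qquad\lambda=x-y,
$$
gives the complexification of the metric $e^{3X}dX^2+e^XdY^2$, which has three projective vector fields \cite{BMM}. The seed $t=w^3+w^{-3}$, $s=i(w^4-w^{-4})$ gives a Riemannian metric with a cubic and a quartic integral.
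\end{Ex}

\subsubsection{Geometric characterization of the non-magnetic and of the polynomial case}

For a general superintegrable metric, time reversal acts on the integrals of Theorem \ref{th.canonical} by a birational map that need not be linear. To describe all the possibilities, consider the following polynomials $P(A,B)$:
\begin{equation}\label{eq.list}
\begin{array}{lll}
(\mathrm A_0)\ \ B, & (\mathrm A)\ \ B^2+c(A), & (\mathrm D)\ \ AB^2+c(A),\\[3pt]
(\mathrm E_6)\ \ B^3+A^4+\cdots,\quad & (\mathrm E_7)\ \ B^3+A^3B+\cdots,\quad & (\mathrm E_8)\ \ B^3+A^5+\cdots.
\end{array}
\end{equation}
Here $c\neq0$ is a polynomial without multiple roots. In the second row the dots stand for terms of lower weight, where $(A,B)$ have weights $(3,4)$, $(2,3)$ and $(3,5)$ respectively, and the curve $P=0$ is smooth. On the surface $\Sigma_P=\{C^2=P(A,B)\}$ we consider the form $\omega=dA\wedge dB/C$ and the involution $\iota:C\mapsto-C$.

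\begin{Def}\label{def.adm}
Let $\omega$ be a rational $2$-form on a smooth projective surface $X$. An immersion $\gamma:\PP^1\to X$ is \emph{admissible} if it meets the support of $\div\omega$ exactly at $w=0$ and $w=\infty$, transversally, at smooth points of this support where $\omega$ has a double pole.

A \emph{symmetric seed of type $P$} is an admissible immersion into a smooth projective model of $\Sigma_P$ on which $\iota$ is biregular, such that $A(w)$ and $B(w)$ are even and $C(w)$ is odd.
\end{Def}

\begin{Th}\label{th.metric}
\begin{enumerate}
\item[(a)] The symmetric seeds close to a given one form a $3$-dimensional manifold. Let $M$ be a surface in it transverse to the reparametrizations $w\mapsto\mathrm{const}\cdot w$. If a dot denotes the derivative along $v\in TM$, then
$$
\frac{\dot B\,dA-\dot A\,dB}{C}=\theta_1(v)\,dw+\theta_2(v)\,d(w^{-1})
$$
for a coframe $\theta_1,\theta_2$ on $M$. The metric $g=4\theta_1\theta_2$ has the integrals $A,B,C$, and $\{A,B\}=C$.
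\item[(b)] Near a general point, every superintegrable metric is obtained in this way, with $P$ in the list \eqref{eq.list} and with $\K=\C(A,B,C)$.
\item[(c)] Every polynomial of the list admits symmetric seeds.
\end{enumerate}
\end{Th}

A seed with $r=2$ consists of Laurent polynomials, so its standard model is polynomially superintegrable. The general criterion is as follows. In Proposition \ref{prop.X} we associate with every superintegrable system a rational surface $X$ with function field $\K$, and a $2$-form on $X$ without zeros. Let $\Pi$ be its polar divisor.

\begin{Th}\label{th.poly}
A superintegrable system is polynomially superintegrable if and only if the intersection matrix of the components of $\Pi$ has a positive eigenvalue.
\end{Th}

A generic metric has no nontrivial polynomial integral, even locally \cite{KM}. Nevertheless, the metrics of Example \ref{ex.1} are numerous enough to approximate all others.

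\begin{Th}\label{th.jets}
For every $n$, the $n$-jet at a point of any $2$-dimensional Riemannian, Lorentzian or holomorphic metric is the $n$-jet of a polynomially superintegrable metric of the same kind.
\end{Th}

Thus no nontrivial differential equation is satisfied by all polynomially superintegrable metrics. In particular, the answer to the problem could not consist of finitely many finite-dimensional families, as it does for projective symmetries.

\begin{Rem}
Like the classification of Koenigs, ours is complex and concerns general points. We do not enumerate the real forms. Different seeds may give the same system, since the pair of Theorem \ref{th.canonical} is unique only up to a birational area-preserving map of the plane. For Hamiltonians with a potential, the results describe each energy level separately.
\end{Rem}

\section{Proof of Theorems \ref{th.main}--\ref{th.jets}}

\subsection{Ideas and plan of the proof}

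The trajectories through a point of $M$ form a rational curve in the space of all trajectories. This is the twistor point of view of Hitchin \cite{Hitchin} and of LeBrun and Mason \cite{LM}. For a superintegrable system we can replace the space of trajectories by a projective surface $X$ with function field $\K$, and $\Omega$ descends to a rational $2$-form $\omega$ on $X$.

The key observation is that, after suitable blow-ups, the rational curves avoid the zeros of $\omega$. Since they have positive self-intersection, the Hodge index theorem allows us to contract all these zeros. Hence $X$ can be chosen to be a rational Poisson surface, and such surfaces are very restricted \cite{BM,Rains}. The two null directions produce a double pole of $\omega$, and this leaves only one birational type, the plane with its area form.

Section \ref{sec.prelim} collects the known facts that we use. The standard models are studied in Section \ref{sec.models}, and $X$ is constructed in Section \ref{sec.X}. Theorems \ref{th.main} and \ref{th.canonical} are completed in Section \ref{sec.canonical}. Section \ref{sec.reversal} repeats the argument in the presence of time reversal, and Section \ref{sec.jets} proves Theorem \ref{th.jets}.

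\subsection{Known facts used in the proof}\label{sec.prelim}

We use the basic theory of smooth projective surfaces \cite{Beauville}: the adjunction formula, the Hodge index theorem, contraction of $(-1)$-curves, and Tsen's theorem that a conic over $\C(\tau)$ is isomorphic to a line. A surface containing an irreducible curve $\Gamma$ with $\Gamma^2\geq0$ and $K_X\cdot\Gamma<0$ is birationally ruled. A rational surface other than $\PP^2$ has a \emph{ruling}, i.e., a morphism to $\PP^1$ with general fibre $\PP^1$. Any ruling becomes a $\PP^1$-bundle after contracting curves in its fibres.

When a point is blown up, the order of a rational $2$-form $\omega$ along the exceptional curve is one plus the multiplicity of $\div\omega$ at that point. So the absence of zeros is preserved by blow-ups of points of the polar curve. It is also preserved by contractions. We call $\omega$ \emph{logarithmic} if it has only simple poles on every smooth model. This is the case if, on one model, its polar divisor is reduced and has only nodes.

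We also need the classification of involutions, due to Bertini and proved in the following form by Bayle and Beauville \cite[Theorem 1.4]{BB}. Let $\iota\neq\mathrm{id}$ be a biregular involution of a rational surface. After equivariant contractions, one of the following holds:
\begin{itemize}
\item $\iota$ maps the fibres of some ruling to fibres;
\item the surface is $\PP^2$, or it is $\PP^1\times\PP^1$ and $\iota$ exchanges the factors;
\item the surface is a double plane branched along a smooth quartic, and $\iota$ is the covering involution (Geiser);
\item the surface is a del Pezzo surface of degree one, $C^2=B^3+f_4(A,A')B+f_6(A,A')$ in $\PP(1,1,2,3)$, and $\iota$ is $C\mapsto-C$ (Bertini).
\end{itemize}

Finally, let $\gamma$ be a morphism to $X$ from $\PP^1$, or from two copies of $\PP^1$ joined at a node, with $H^1(\gamma^*TX)=0$. Then its deformations are unobstructed. In the first case they form a manifold with tangent space $H^0(\gamma^*TX)$. In the second case the deformation space of the curve together with the map is smooth, and it submerses onto the deformation space of the node \cite{Kollar,FP}.

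\subsection{On the standard models}\label{sec.models}

Consider a holomorphic family of pairs $(t,s)$ of rational functions of $w$, and a vector $v$ tangent to the parameter space. We associate with $v$ the $1$-form
$$
\kappa(v)=\dot s\,dt-\dot t\,ds
$$
on $\PP^1$. It is the restriction of $-i_v(dt\wedge ds)$ to $\PP^1$, so it does not depend on which coordinate of $\PP^1$ is kept fixed when differentiating along $v$. For a family of seeds with constant $k_a$, we may keep $\zeta_a$ fixed near $w_a$. Then $\dot t=0$, and \eqref{eq.times} gives
\begin{equation}\label{eq.kappa}
\kappa(v)=\dot T_{a0}\frac{d\zeta_a}{\zeta_a}+\sum_{j\geq1}\dot T_{aj}\,d(\zeta_a^{\,j})+\text{(a form holomorphic at $w_a$)}.
\end{equation}

\begin{Lemma}\label{lem.times}
Fix $k_a\geq1$ and $l_a\geq0$. Consider the manifold of seeds such that $t$ has poles of orders $k_a$ and $s$ has poles of orders at most $l_a$. The times $T_{aj}$, $0\leq j\leq k_a+l_a$, define a local biholomorphism from this manifold to the hyperplane $\sum_aT_{a0}=0$.
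\end{Lemma}

\begin{proof}
The relation is the residue theorem. There are $r-2$ parameters for the poles, $\sum k_a$ for $t$ and $1+\sum l_a$ for $s$. Hence both spaces have dimension $r-1+\sum(k_a+l_a)$, and it suffices to prove that the differential is injective.

Suppose that all $\dot T_{aj}$ vanish. By \eqref{eq.kappa}, $\kappa(v)$ is holomorphic on $\PP^1$, so it is zero. Therefore $(\dot t,\dot s)=h\cdot(t_w,s_w)$ for a rational function $h$. By the third condition of Definition \ref{def.seed}, $h$ is regular away from the $w_a$. For $a\geq3$, the pole of $\dot t$ at $w_a$ has order at most $k_a+1$, so $h=\dot t/t_w$ is regular there. At $0$ it has order at most $k_2$, so $h(0)=0$. At $\infty$ we have $\dot t=O(w^{k_1-1})$, so $h$ is bounded. Thus $h=0$ and $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.main}(a)]
A meromorphic $1$-form on $\PP^1$ is determined by its polar parts. By \eqref{eq.ulambda} and \eqref{eq.kappa}, the family defining a standard model therefore satisfies
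$$
\kappa(\partial_x)=dw,\qquad\kappa(\partial_y)=\lambda\,d(w^{-1}).
$$
Let $S$ be the primitive of $s\,dt$ along $\PP^1$ normalized by
$$
S=T_{10}\log\zeta_1+\sum_{j\geq1}T_{1j}\zeta_1^{\,j}+O(\zeta_1^{-1})\qquad\text{at }w=\infty .
$$
The form $dS-s\,dt$ on $M\times\PP^1$ has no $dw$ term, so it equals $p\,dx+q\,dy$. Here $p$ and $q$ are the derivatives of $S$ with respect to $x$ and $y$ at fixed $t$. Their differentials along $\PP^1$ are $\kappa(\partial_x)$ and $\kappa(\partial_y)$. At $w=\infty$ we have $p=\zeta_1+O(w^{-1})$ and $q=O(w^{-1})$. Hence
\begin{equation}\label{eq.dS}
dS-s\,dt=(w+u)\,dx+\lambda w^{-1}dy .
\end{equation}
The right-hand side is the form \eqref{eq.alpha} of the system \eqref{eq.model}. Differentiating, we obtain $\Omega=dt\wedge ds$, which is the assertion.
\end{proof}

By \eqref{eq.dS}, $S$ is a complete integral of the Hamilton--Jacobi equation $(S_x-u)S_y=\lambda$, with parameter $t$. It is the sum of a rational function of $w$, whose coefficients are algebraic in $(x,y)$, and of $-\sum_{a\geq2}T_{a0}\log(w-w_a)$. Corollary \ref{cor.HJ} will thus follow from Theorem \ref{th.main}(b).

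\begin{Rem}\label{rem.sym}
By Lemma \ref{lem.times}, symmetries of a seed pass to its family. Suppose that one of $t,s$ is odd and the other is even. The corresponding map $(t,s)(w)\mapsto(\mp t,\pm s)(-w)$ on nearby seeds preserves $T_{11}$ and $T_{21}$, and permutes the other times up to constant factors. It fixes the given seed, hence it fixes every seed of the family. Then $\zeta_1$ is odd and $u\equiv0$.

Similarly, suppose that $r=2$, that $\lambda>0$ for the given seed, and that $t,s$ are real on the circle $|w|^2=\lambda$. The map sending a seed to $\overline{(t,s)(\lambda/\bar w)}$ exchanges $T_{1j}$ with $\overline{T_{2j}}$ and replaces $\lambda$ by $\bar\lambda$. So $\lambda(x,\bar x)$ is real and the metric is Riemannian. If instead the seed has real coefficients and real $\lambda$, the metric is Lorentzian for real $x,y$.
\end{Rem}

\subsection{On the existence of a Poisson surface of trajectories}\label{sec.X}

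In this section $(g,\beta)$ is a superintegrable system.

\subsubsection{The field of integrals}

The next lemma is a counting argument of a classical type; compare \cite{Andreotti} and, for polynomial integrals, \cite{Mat}.

\begin{Lemma}\label{lem.field}
The field $\K$ is finitely generated and has transcendence degree $2$ over $\C$.
\end{Lemma}

\begin{proof}
Fix $m\in M$ and coordinates $x_1,x_2$ centred at $m$, with $dx_i=\theta_i$ at $m$. Let $Q$ be a polynomial in $w$ whose coefficients are holomorphic at $m$ and do not all vanish there. Let $V(Q,d)$ be the space of integrals $F$ such that $QF$ is a polynomial in $w$ of degree at most $d$ with coefficients holomorphic at $m$. We claim that
\begin{equation}\label{eq.count}
\dim V(Q,d)\leq(d+1)^2 .
\end{equation}
If $d_M$ is the differential along $M$, the equation $dF\wedge\Omega=0$ reads
$$
d_MF\wedge(\theta_1-w^{-2}\theta_2)=F_w\,d_M\alpha .
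$$
So the lowest term $F_j$ of the Taylor expansion of $F$ in $x_1,x_2$, of degree $j$, satisfies $d_MF_j\wedge(w^2dx_1-dx_2)=0$. The lowest term of $QF$ is therefore $c(w)(w^2x_1-x_2)^j$. The coefficients of $x_2^j$ and $x_1^j$ show that $c$ is a polynomial of degree at most $d-2j$. Filtering $V(Q,d)$ by $j$, we obtain \eqref{eq.count}.

Take integrals $F,G$ with $\{F,G\}\neq0$. They are algebraically independent. Let $h_1,\dots,h_e\in\K$ be linearly independent over $\C(F,G)$. At a general point $m$ we have $1,F,G\in V(Q,d)$ and $h_i\in V(Q',d')$ for suitable $Q,Q',d,d'$, where $d$ depends only on $F$ and $G$. The products $h_iF^aG^b$ with $a+b\leq n$ are linearly independent elements of $V(Q'Q^n,d'+nd)$. Letting $n\to\infty$ in \eqref{eq.count}, we get $e\leq2d^2$. Thus $\K$ is a finite extension of $\C(F,G)$.
\end{proof}

Let $X$ be a smooth projective surface with function field $\K$. The integrals define a meromorphic map $\varphi:M\times\PP^1\dashrightarrow X$. The rational form $\omega=dF\wedge dG/\{F,G\}$ on $X$ satisfies
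$$
\varphi^*\omega=\Omega .
$$
For general $m$, the map $\varphi$ is holomorphic near $\{m\}\times\PP^1$. We write $\gamma_m=\varphi(m,\cdot)$ and denote by $\Gamma$ the class of its image.

\subsubsection{Removal of the zeros of $\omega$}

\begin{Prop}\label{prop.X}
The surface $X$ is rational, and it can be chosen so that:
\begin{enumerate}
\item[(i)] for general $m$, $\gamma_m$ is an admissible immersion and avoids any given finite set;
\item[(ii)] $\Gamma^2>0$, and there is no $(-1)$-curve $E$ with $\Gamma\cdot E=0$;
\item[(iii)] $\omega$ has no zeros;
\item[(iv)] if $\beta=0$, time reversal acts on $X$ by a biregular involution $\iota$ with $\iota^*\omega=-\omega$.
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Blow-ups.} Start with a model on which the support of $\div\omega$ lies in a divisor $D$ with normal crossings. Only finitely many components $H$ of $\varphi^{-1}(D)$ dominate $M$, and over a neighbourhood of a general point they are unions of disjoint sections. The hypersurfaces $w=0$ and $w=\infty$ are among them, since $\Omega$ has poles there. Blowing up points of $D$, and replacing $D$ by its total transform, does not change this collection.

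Suppose that $\varphi$ maps some $H$ to a point. The pull-back of a local volume form at that point is holomorphic and vanishes along $H$ to a finite order. Blow up the point. The old volume form vanishes on the exceptional curve, so the order computed with a volume form of the new surface is strictly smaller. After finitely many steps, $\varphi$ is therefore nonconstant on every $H$.

Near a general point of $H$ there are now coordinates $(z_1,z_2)$ on $X$ with $D=\{z_1=0\}$, and functions $\sigma,\tau$ on $M\times\PP^1$ with independent differentials, such that $H=\{\sigma=0\}$ and $\varphi=(\sigma^e,\tau)$ for some $e\geq1$. If $\omega$ has order $n$ along $z_1=0$, then
\begin{equation}\label{eq.order}
1+\operatorname{ord}_H\Omega=e\,(1+n).
\end{equation}
The left-hand side is $-1$ if $H$ is $w=0$ or $w=\infty$, and it is $1$ otherwise. So $e=1$ in both cases, with $n=-2$ in the first case and $n=0$ in the second.

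Hence a general $\gamma_m$ meets the support of $\div\omega$ exactly as in Definition \ref{def.adm}. It is an immersion at $0$ and $\infty$ by transversality, and elsewhere because $i_{\partial_w}\Omega\neq0$. The map $\varphi$ has rank $2$ for $w\in\C^*$ and is nonconstant on $w=0$ and on $w=\infty$. Its fibres thus have dimension at most one and do not dominate $M$. This proves (i).

An immersion of $\PP^1$ is birational onto its image. Therefore $K_X\cdot\Gamma=-4$, and the adjunction formula gives $\Gamma^2\geq2$. It follows that $X$ is birationally ruled. On a surface ruled over a curve of positive genus, rational curves lie in the fibres and have nonpositive self-intersection. So $X$ is rational.

\smallskip
\emph{Contractions.} Contract $(-1)$-curves $E$ with $\Gamma\cdot E=0$ as long as there are any. They are disjoint from a general $\gamma_m$, so (i) is preserved and we reach (ii). Write $\div\omega=Z-\Pi$, where $Z$ and $\Pi$ are effective and have no common component. By (i), $\Gamma\cdot Z=0$. If $Z\neq0$, the Hodge index theorem gives $Z^2<0$, whence
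$$
K_X\cdot Z=Z^2-\Pi\cdot Z<0 .
$$
Then some component $E$ of $Z$ has $K_X\cdot E<0$. It also has $\Gamma\cdot E=0$, hence $E^2<0$. So $E$ is a $(-1)$-curve, contrary to (ii). This proves (iii).

\smallskip
\emph{Time reversal.} If $\beta=0$, start with a model on which $\iota$ is biregular and blow up orbits of points. The class $\Gamma$ is invariant, since $\iota\gamma_m(w)=\gamma_m(-w)$. If $E$ is a $(-1)$-curve with $\Gamma\cdot E=0$, then $(E+\iota E)^2<0$, so $E$ and $\iota E$ are equal or disjoint. Hence the contractions can also be made equivariantly.
\end{proof}

\subsubsection{Proof of Theorem \ref{th.poly}}

Suppose that a divisor supported on $\Pi$ has positive square. Replacing its coefficients by their absolute values does not decrease the square, so we may assume it effective. By Riemann--Roch it is big. Hence there are two algebraically independent functions on $X$ with poles only on $\Pi$. By Proposition \ref{prop.X}(i) they are polynomial integrals.

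Conversely, let $F,G$ be polynomial integrals with $\{F,G\}\neq0$, and let $D$ be the smallest effective divisor bounding their poles. The linear system spanned by $1,F,G$ has no fixed component and defines a dominant map to $\PP^2$. So $D^2>0$.

Let $E$ be a component of $D$ not contained in $\Pi$. Then $\Gamma\cdot E=0$: otherwise, by (i), $F$ or $G$ would have a pole at some $w\in\C^*$ for general $m$. Thus $E^2<0$. Since $K_X\cdot E=-\Pi\cdot E\leq0$ and $E$ is not a $(-1)$-curve, $E$ is disjoint from $\Pi$. These components $E$ therefore span a negative definite space orthogonal to the components of $\Pi$. It follows that the part of $D$ supported on $\Pi$ has positive square. \qed

\subsection{Canonical coordinates and completion of the proof of Theorems \ref{th.main} and \ref{th.canonical}}\label{sec.canonical}

Consider a ruling of a rational surface, with coordinate $\tau$ on the base, and a rational $2$-form $\omega$ without zeros. Write $\omega=d\tau\wedge\nu$, where $\nu$ is a $1$-form on the generic fibre. Since $\nu$ has no zeros, it has either one double pole or two simple poles. In the first case we put $\delta=0$. In the second case we denote the residues by $\pm\delta^{-1/2}$, with $\delta\in\C(\tau)$. The quadratic differential $d\tau^2/\delta$ does not depend on the choice of coordinates.

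\begin{Lemma}\label{lem.ruling}
If $\omega$ is not logarithmic, then $\delta$ is $0$, $1$ or $\tau$ after a M\"obius change of $\tau$. In each of these three cases the function field is $\C(t,s)$, with $\omega=dt\wedge ds$.
\end{Lemma}

\begin{proof}
Contract to a $\PP^1$-bundle. In any local trivialization we have $\nu=dz/(az^2+bz+c)$ with $a,b,c$ holomorphic in $\tau$, because $\omega$ has no zeros. Here $\delta=b^2-4ac$. So $\delta\,\partial_\tau^2$ is a holomorphic section of the square of $T\PP^1$. Unless it vanishes identically, it has four zeros counted with multiplicity.

Let $\delta\neq0$. After adjoining $\sqrt\delta$, there is a fractional linear function $\sigma$ of $z$ whose zero and pole are the poles of $\nu$, and
$$
\omega=\frac{d\tau}{\sqrt\delta}\wedge\frac{d\sigma}{\sigma}.
$$
Suppose that all four zeros have multiplicity at most two. Then $d\tau/\sqrt\delta$ has at most simple poles on the Riemann surface of $\sqrt\delta$. Thus $\omega$ becomes a product of two $1$-forms with logarithmic poles, and such a product has only simple poles on every model. But by \eqref{eq.order} a multiple pole remains multiple on a finite cover. This contradicts the hypothesis. Hence there is a zero of multiplicity $3$ or $4$. Placing it at infinity and making an affine change of $\tau$, we get $\delta=\tau$ or $\delta=1$.

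If $\delta=0$, move the pole of $\nu$ to $z=\infty$. Then $\omega=h(\tau)\,d\tau\wedge dz=d\tau\wedge d(hz)$.

If $\delta=1$, the function field is $\C(\tau,\sigma)$ and $\omega=d(\tau/\sigma)\wedge d\sigma$.

If $\delta=\tau=\rho^2$, take $\sigma=(z-z_+)/(z-z_-)$, where $z_\pm$ are the two conjugate poles of $\nu$. The function field is the subfield of $\C(\rho,\sigma)$ fixed by $(\rho,\sigma)\mapsto(-\rho,\sigma^{-1})$. It is generated by
$$
t=\frac{2\rho}{\sigma-\sigma^{-1}},\qquad s=\sigma+\sigma^{-1},
$$
and $dt\wedge ds=2\,d\rho\wedge d\sigma/\sigma=\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.canonical}]
On the surface $X$ of Proposition \ref{prop.X}, the form $\omega$ has no zeros and has a double pole. If $X=\PP^2$, blow up a point of the polar curve. Then $X$ has a ruling, and Lemma \ref{lem.ruling} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.main}(b)]
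Take $t,s$ as in Theorem \ref{th.canonical}, so that $\Omega=dt\wedge ds$. Replacing $t$ by $t+cs$ with a general constant $c$, we may assume that for general $m$ every pole of $s(m,\cdot)$ is a pole of $t(m,\cdot)$. Near a general point of $M$ these poles form disjoint sections and have constant orders. They include $0$ and $\infty$, where $\Omega$ has poles. Away from them, $t_w$ and $s_w$ have no common zero, because $i_{\partial_w}\Omega\neq0$. After multiplying $w$ by a function on $M$, and rescaling $\theta_1,\theta_2$ accordingly, the pairs $(t,s)(m,\cdot)$ form a family of seeds.

By \eqref{eq.alpha}, for this family
$$
\kappa(v)=\theta_1(v)\,dw+\theta_2(v)\,d(w^{-1}).
$$
Comparison with \eqref{eq.kappa} gives $dT_{11}=\theta_1$ and $\lambda\,dT_{21}=\theta_2$, and shows that all the other times are constant. So $x=T_{11}$ and $y=T_{21}$ are local coordinates on $M$. By Lemma \ref{lem.times}, our family is the one that defines a standard model. By part (a), this model has the same form $\Omega=dt\wedge ds$ as the given system. Hence the two systems coincide.
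\end{proof}

\subsection{Time reversal and proof of Theorem \ref{th.metric}}\label{sec.reversal}

\subsubsection{The metric of a symmetric seed}

Let $\gamma:\PP^1\to X$ be a symmetric seed. Since $\gamma$ is admissible, the map $v\mapsto\omega(d\gamma,v)$ gives an exact sequence
$$
0\to T\PP^1\to\gamma^*TX\to K_{\PP^1}(2[0]+2[\infty])\to0 .
$$
Both outer terms have degree $2$. Hence the morphisms close to $\gamma$ form a manifold with tangent space $H^0(\gamma^*TX)$.

The symmetric morphisms are the fixed points of the involution $\gamma(w)\mapsto\iota\gamma(-w)$. They form a submanifold, tangent to the invariant sections. The invariant sections of $T\PP^1$ are the multiples of $w\partial_w$. Since $\iota^*\omega=-\omega$, those of the quotient are the odd forms, which are spanned by $dw$ and $d(w^{-1})$. So the submanifold has dimension $3$. Its points near $\gamma$ are admissible: the unique intersection with the polar curve near $w=0$, or near $w=\infty$, cannot move, by symmetry.

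On a transversal $M$ we thus obtain the coframe $\theta_1,\theta_2$ of the statement. Let $\varphi:M\times\PP^1\to X$ be the evaluation map. The form $\varphi^*\omega-d(w\theta_1+w^{-1}\theta_2)$ is closed and has no $dw$ term, so it does not depend on $w$. It is also odd in $w$, so it vanishes. Hence $\varphi^*\omega$ is the form $\Omega$ of the metric $4\theta_1\theta_2$. This proves (a).

\subsubsection{Normal forms of the involution}

Let $g$ be a superintegrable metric and let $X$ be as in Proposition \ref{prop.X}. The curves $\gamma_m$ are admissible and symmetric, and
$$
\omega(d\gamma_m,\dot\gamma_m)=\theta_1(v)\,dw+\theta_2(v)\,d(w^{-1}).
$$
So they form a transversal as in (a), and the metric obtained from it is $g$. To prove (b), it remains to show that $(X,\omega,\iota)$ is birational to one of the surfaces $\Sigma_P$.

Contract to one of the cases listed in Section \ref{sec.prelim}. The form $\omega$ still has no zeros and is not logarithmic. On $\PP^2$ and on $\PP^1\times\PP^1$, the curve of fixed points meets the polar curve; blow up a common point. From $\PP^2$ we obtain a surface with an invariant ruling. From $\PP^1\times\PP^1$ we obtain $\PP^2$ by contracting the two lines through that point. Four cases remain.

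\medskip\noindent\textbf{Case 1: $\iota$ preserves every fibre of a ruling.}
Then $\iota^*\nu=-\nu$. A $1$-form on a line with simple poles at the two fixed points of an involution is invariant. So the polar divisor of $\nu$, being invariant, is a fibre of the quotient map of the generic fibre by $\iota$. By Tsen's theorem, the field of invariants is $\C(\tau,z)$, and we place the image of the poles at $z=\infty$. Then $\nu=dz/\sqrt R$, where $R\in\C(\tau)[z]$ has degree one if $\delta=0$, and has degree two and leading coefficient $\delta$ otherwise.

Put $A=\tau$. If $R=bz+c$, the function $B=R/b^2$ gives $\omega=dA\wedge dB/\sqrt B$, which is $(\mathrm A_0)$. Otherwise $\delta=1$ or $\delta=A$ by Lemma \ref{lem.ruling}. Completing the square, we may write $R=\delta z^2+c(A)$ with $c\neq0$. A substitution $z=h(A)B$ replaces $c$ by $c/h^2$, so we can make $c$ a polynomial without multiple roots. This gives (A) or (D).

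\medskip\noindent\textbf{Case 2: $\iota$ preserves a ruling and acts nontrivially on its base.}
If $\delta\neq0$, the differential $d\tau^2/\delta$ is invariant. No nontrivial M\"obius map preserves $d\tau^2/\tau$. So we may assume that $\delta\in\{0,1\}$ and $\iota^*\tau=-\tau$. By Tsen's theorem, $\K=\C(\tau,z)$ with $z$ invariant. The form $\nu$ is invariant, so its coefficients lie in $\C(\tau^2)$. Since $\delta\in\{0,1\}$, its poles are also defined over $\C(\tau^2)$. The proof of Lemma \ref{lem.ruling} then yields generators $t,s$ with $t$ odd, $s$ even and $\omega=dt\wedge ds$. With $A=-s/2$, $B=t^2$ and $C=t$ we get $(\mathrm A_0)$.

\medskip\noindent\textbf{Case 3: the Geiser involution.}
Anticanonical curves are the preimages of lines. Take the line corresponding to the polar curve as the line at infinity. Then $\omega=dA\wedge dB/\sqrt P$, where $P=0$ is the branch quartic. If the line meets the quartic with multiplicities at most two, the polar curve is reduced with only nodes, and $\omega$ is logarithmic. So there is a point of multiplicity $4$ or $3$. After a linear change of coordinates, the terms of degree four of $P$ are $A^4$ or $A^3B$. The quartic is smooth at this point, so $B^3$ occurs in $P$. Rescaling $A$ and $B$, we get $(\mathrm E_6)$ or $(\mathrm E_7)$.

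\medskip\noindent\textbf{Case 4: the Bertini involution.}
The anticanonical pencil is spanned by $A$ and $A'$, and we may assume that the polar curve is $A'=0$. In the chart $A'=1$, $\omega$ is a constant multiple of $dA\wedge dB/C$. The polar curve is a Weierstrass cubic. It must be cuspidal, since $\omega$ is not logarithmic. Hence $f_4(A,1)$ has degree at most $3$ and $f_6(A,1)$ has degree at most $5$. The surface is smooth at the cusp, so the latter degree is exactly $5$. Rescaling, we get $(\mathrm E_8)$. This proves (b).

\subsubsection{Existence of symmetric seeds}

Let $P$ belong to the list. We first find a curve $N$, on some model of $\Sigma_P$, which consists of fixed points of $\iota$ and is a double pole of $\omega$.

Give $A,B$ coprime integer weights $a,b$. For $(\mathrm A_0)$ take $(a,b)=(0,1)$. In the other cases take $a>0$ and require that the two leading monomials in \eqref{eq.list} have the same weight. In every case the weighted degree $d$ of $P$ satisfies $\mu:=2(a+b)-d>0$. These weights define a curve at infinity of a toric compactification of the $(A,B)$-torus. Along it, $\omega^2=(dA\wedge dB)^2/P$ has order $-\mu-2$. If $\mu>1$, the leading part of $P$ is a binomial, so the curve $P=0$ crosses this curve transversally. Blowing up the crossing raises the order by one and produces a new such crossing. After $\mu-1$ steps we reach a curve along which $\omega^2$ has order $-3$. The double cover $\Sigma_P$ is ramified over it, and this gives $N$.

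In particular, $\omega$ is not logarithmic. In the cases (E), it has no zeros on the del Pezzo model described above. In the other cases, the ruling by $A$ has $\delta=0$, $1$ or $A$. So the proof of Lemma \ref{lem.ruling} identifies $(\Sigma_P,\omega)$ birationally with $(\PP^2,dt\wedge ds)$. Choose a smooth model $X$ containing $N$, on which $\iota$ is biregular and which maps holomorphically to this $\PP^2$. The line at infinity $L$ is a triple pole of $\omega$. It is not fixed pointwise by $\iota$, since $\iota^*\omega=-\omega$ forces the order along a curve of fixed points to be even.

Choose a germ of a smooth curve through a general point $o\in N$, transverse to $N$ and to its own image under $\iota$. It is given by two Laurent series $t(z),s(z)$. Take rational functions that agree with them to high order at $z=0$ and have sufficiently many further common simple poles, with general residues. They define a curve $\gamma:\PP^1\to X$ with the prescribed tangent at $o$. At any other point the $1$-jets of $t,s$ can be varied freely. So a general such $\gamma$ is an immersion and, for $z\neq0$, avoids the curves contracted by $X\to\PP^2$. It meets the support of $\div\omega$ only at $o$ and, transversally, at general points of $L$. Its normal bundle has nonnegative degree.

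Join $\gamma$ and $\iota\gamma$ at $o$. The deformations of this nodal map are unobstructed. The involution acts on them, and it acts on the deformation $z_1z_2=\varepsilon$ of the node by $z_1\leftrightarrow z_2$, fixing $\varepsilon$. Hence there are symmetric smoothings. Such a smoothing is an immersed $\PP^1$. The two fixed points of its involution map near $o$, and therefore to $N$. The local intersection number with $N$ is $2$, so both intersections are transverse. The remaining intersections with the support of $\div\omega$ are distinct, transverse, and lie on triple poles. Three blow-ups along the curve at each of them remove these intersections. The result is a symmetric seed, which proves (c). \qed

\subsection{Proof of Theorem \ref{th.jets}}\label{sec.jets}

We may assume that $n\geq1$ and that the metric is analytic, so that $g=4\lambda\,dx\,dy$ near the origin and $\alpha=w\,dx+\lambda w^{-1}dy$. We write $O(n)$ for terms of order at least $n$ in $(x,y)$. The plan is to construct integrals $t,s$ up to such terms, and to use their values at the origin as a seed.

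Functions constant on the trajectories are the solutions of
$$
f_y=-\lambda w^{-2}f_x-\lambda_xw^{-1}f_w .
$$
Let $\zeta,\xi$ be the solutions, defined near $\{0\}\times\C^*$, that equal $w$ and $x$ on $y=0$. Then $\Omega=d\zeta\wedge d\xi$, $\zeta$ is odd and $\xi$ is even. For $i\geq1$, the coefficient of $y^i$ in $\zeta/w$ and in $\xi$ is a polynomial in $w^{-2}$ of degree at most $i$, without constant term. Exchanging the roles of $(x,w)$ and $(y,\lambda/w)$, we define solutions $\zeta',\xi'$ that equal $\lambda/w$ and $y$ on $x=0$. For an odd $k>2n+1$ and a constant $c$, put
$$
t=\zeta^k+\zeta'^k+c\,(\zeta\xi-\zeta'\xi').
$$
Up to $O(n+1)$, this is an odd Laurent polynomial with extreme terms $w^k$ and $\lambda^kw^{-k}$.

Setting $y=0$, we see that $t=\sum_jt_j(\zeta)\xi^j$ with Laurent polynomials $t_j$. The derivative of $t_0=\zeta^k+\lambda(0)^k\zeta^{-k}$ has simple zeros. The constant $c$ contributes $2c\zeta$ to $t_1$, so for general $c$ the function $t_1$ does not vanish at these zeros.

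We now solve $t_\zeta s_\xi-t_\xi s_\zeta=1$ by a series $s=\sum_js_j(\zeta)\xi^j$. The term $s_0$ is arbitrary. Each $s_{j+1}$ is obtained from the preceding terms and their first derivatives by a division by $dt_0/d\zeta$. Near each zero of $dt_0/d\zeta$ we have $t_\xi\neq0$, so the equation has a local holomorphic solution. Choose a Laurent polynomial $s_0$ that agrees to order $2n$, at each of these zeros, with the restriction of the local solution to $\xi=0$. Every step of the recursion lowers the order of agreement by at most two. Hence $s_1,\dots,s_n$ have no poles in $\C^*$ and are Laurent polynomials. Let $s$ be the even part of $\sum_{j\leq n}s_j(\zeta)\xi^j$. Since $t$ is odd,
$$
dt\wedge ds=\Omega+O(n).
$$

Replace $t,s$ by their Taylor polynomials of degree $n$ in $(x,y)$. The last equation still holds. We obtain a family of seeds with $r=2$, for which the coefficient in \eqref{eq.ulambda} is $\lambda+O(n+1)$, and
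$$
\kappa(\partial_x)=dw+O(n),\qquad\kappa(\partial_y)=\lambda\,d(w^{-1})+O(n).
$$
By \eqref{eq.kappa}, the functions $T_{11}-x$, $T_{21}-y$ and all the other times are constant up to $O(n+1)$. By Lemma \ref{lem.times}, the family agrees up to $O(n+1)$ with the one defining the standard model of the seed at the origin, after a translation of the coordinates. So this model has the same $n$-jet as $g$. It is a metric by Remark \ref{rem.sym}, and its integrals $t,s$ are polynomial.

If $g$ is Lorentzian, take $c$ real. If $g$ is Riemannian, complex conjugation exchanges $(\zeta,\xi)$ with $(\zeta',\xi')$, and we take $c$ imaginary. In both cases $t$ is real, and we may replace $s$ by its real part. By Remark \ref{rem.sym}, the standard model is then Lorentzian or Riemannian, respectively. \qed

\end{document}
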